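\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ub}{\overline u}
\def\p{\partial}
\def\e{\varepsilon}

\begin{document}
\title[Monotone solutions of the Lane--Emden equation]{Monotone solutions of the Lane--Emden equation in epigraphs and in the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of $-\Delta u=u^p$ that increase in one direction. For every $p>1$ and $N\ge2$, we prove that there is no such positive solution in $\R^N$, nor in any Lipschitz epigraph with zero boundary data. No bound on the solution is assumed, and the epigraph need not lie in a half-space. In contrast, monotone solutions exist in some smooth epigraph exactly when $p$ is at least the Joseph--Lundgren exponent of dimension $N-1$. We also show that $-\Delta u=f(u)$ has a bounded monotone entire solution for some $f\ge0$ if and only if $N\ge12$.
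\end{abstract}

\maketitle

\section{Introduction}

Let $N=n+1\ge2$ and $p>1$, and write $x=(y,t)\in\R^n\times\R$. This paper concerns the problem
\begin{equation}\label{epi}
-\Delta u=u^p,\;\; u>0\;\;\mbox{in }\Omega_g:=\{t>g(y)\},\qquad u=0\;\;\mbox{on }\p\Omega_g,
\end{equation}
where $g:\R^n\to\R$ is continuous and $u\in C^2(\Omega_g)\cap C(\overline{\Omega_g})$, together with the equation
\begin{equation}\label{ent}
-\Delta u=|u|^{p-1}u\;\;\mbox{in }\R^N.
\end{equation}
A solution is called {\sl monotone} if $u_t>0$. By the strong maximum principle, it is equivalent to ask that $u_t\ge0$ and $u_t\not\equiv0$.

\medskip
The half-space case $g=0$ has a long history, going back to Gidas--Spruck \cite{GS} and Dancer \cite{Da}. Farina \cite{Fa} used the stability of monotone solutions and their limit as $t\to\infty$. His estimates exclude monotone solutions whenever $p<p_c$, where
$$p_c:=\frac{(n-2)^2-4n+8\sqrt{n-1}}{(n-2)(n-10)}\;\;\mbox{if }n\ge11,\qquad p_c:=\infty\;\;\mbox{if }n\le10,$$
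is the Joseph--Lundgren exponent of dimension $n=N-1$.

In the half-space this restriction was removed by Chen--Lin--Zou \cite{CLZ} for bounded solutions, and by Dupaigne--Sirakov--Souplet \cite{DSS} for all monotone solutions. Li--Souplet \cite{LS} recently gave another proof, valid for more general nonlinearities and for the Lane--Emden system. Dupaigne--Farina--Petitt \cite{DFP} treated a class of cones contained in a half-space for all $p>1$, and general cones for restricted $p$. For bounded solutions and general nonlinearities, Qian--Wang--Wei \cite{QWW} covered Lipschitz epigraphs with $g$ bounded from below; see also \cite{BFS,DF}. The results valid for all exponents thus concern domains contained in a half-space. To our knowledge, the following question was open:
$$\mbox{For $p\ge p_c$, are there monotone solutions in a general epigraph, or in $\R^N$?}\leqno{(*)}$$

Two facts make the answer hard to predict. For $p\ge p_c$ there are positive stable solutions in $\R^n$, and the radial ones are ordered, so there are many candidates for the limits of $u$. Moreover, for the Allen--Cahn equation, nontrivial monotone solutions do appear in high dimensions, by the counterexample of del Pino--Kowalczyk--Wei \cite{DKW} to De Giorgi's statement.

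\medskip
We show that the answer to $(*)$ is negative in Lipschitz epigraphs and in $\R^N$.

\begin{thm}\label{tLip}
Let $N\ge2$ and $p>1$. If $g(y)\ge-K(1+|y|)$ for some $K>0$, then \eqref{epi} has no monotone solution.
\end{thm}

\begin{thm}\label{tEnt}
Let $N\ge2$ and $p>1$. Then \eqref{ent} has no positive monotone solution. If $p\ge2$, it has no monotone solution of any sign.
\end{thm}

Neither statement involves a growth condition on $u$. Between these two geometries, however, the answer to $(*)$ is positive. For $p\ge p_c$, set
$$\alpha=\frac2{p-1},\quad m=\frac{n-2}2,\quad L^{p-1}=\alpha(n-2-\alpha),\quad \beta=\sqrt{m^2-pL^{p-1}}.$$
Here $\alpha<m$ and $pL^{p-1}\le m^2$, with strict inequality if $p>p_c$.

\begin{thm}\label{tEx}
Let $N\ge12$ and $p\ge p_c$. Then \eqref{epi} has a bounded monotone solution for some $g\in C^\infty(\R^n)$. If $p>p_c$, this holds for every locally Lipschitz $g$ such that
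$$g(y)\le-|y|^\kappa\quad\mbox{with }\;\kappa>\kappa_0:=\frac{m+\beta-\alpha}{2\beta}.$$
\end{thm}

For fixed $p>1$ we have $p_c\to1$ and $\kappa_0\to1$ as $N\to\infty$. Hence Theorem \ref{tLip} becomes false in high dimensions if $|y|$ is replaced by $|y|^\kappa$, for any $\kappa>1$.

\medskip
Our last result gives the exact thresholds when the epigraph, or the nonlinearity, is left free.

\begin{thm}\label{tAll}
Let $N\ge2$.
\begin{itemize}
\item[(1)] Problem \eqref{epi} has a monotone solution for some continuous $g$ if and only if $N\ge12$ and $p\ge p_c$.
\item[(2)] The equation $-\Delta u=f(u)$ has a bounded monotone solution in $\R^N$ for some nonnegative $f\in C^1(\R)$ if and only if $N\ge12$.
\end{itemize}
\end{thm}

The ``only if'' parts follow from \cite{Fa} and from the Liouville theorem of Dupaigne--Farina \cite{DF}. What is new is that both are optimal.

\medskip
To prove Theorem \ref{tLip}, we compare an average of $u$ in $t$ with its vertical limit. In the half-space this is done in \cite{LS}, with a sine weight on a strip. Strips are not available here, so we average against the heat kernel and are led to a backward parabolic inequality. The positive case of Theorem \ref{tEnt} adapts the convexity method of \cite{CLZ,DSS} to a problem without boundary. For sign-changing solutions the nonlinearity is not convex, and we replace $u_{tt}$ by the Schwarzian derivative of $t\mapsto u(y,t)$.

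\medskip
We shall use three known facts. First, a monotone solution of $-\Delta u=f(u)$ with $f\in C^1$ is {\sl stable}, that is,
$$\int f'(u)\varphi^2\le\int|\nabla\varphi|^2\quad\mbox{for all }\varphi\in C^1_c,$$
since $u_t$ is a positive solution of the linearized equation.

Second, by \cite[Proposition 4]{Fa}, a stable solution of $-\Delta u=|u|^{p-1}u$ in $B_{2R}(x_0)\subset\R^N$ satisfies, for $1\le q<2p+2\sqrt{p(p-1)}-1$,
\begin{equation}\label{far}
\int_{B_R(x_0)}\big(|u|^{q-1}|\nabla u|^2+|u|^{p+q}\big)dx\le C(N,p,q)\,R^{N-2\frac{p+q}{p-1}}.
\end{equation}
Such a $q$ can be chosen with $n<2\frac{p+q}{p-1}$ exactly when $p<p_c$.

Third, let $p\ge p_c$ and $r=|y|$. The radial solutions $U_b$ of $-\Delta U=U^p$ in $\R^n$ with $U_b(0)=b>0$ are decreasing in $r$, and satisfy (see \cite{JL,Wa})
\begin{equation}\label{rad}
0<U_b<U_{b'}<Lr^{-\alpha}\;\;\mbox{for }b<b',\qquad\mbox{hence}\quad pU_b^{p-1}\le\frac{m^2-\beta^2}{r^2}.
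\end{equation}

\section{Existence for $p\ge p_c$}

This section contains the proof of Theorem \ref{tEx}. Let $U=U_1(y)$ and $V=pU^{p-1}$. We first reduce the problem to finding a linear barrier.

\begin{prop}\label{pBar}
Let $D:\R^N\to(0,\infty]$ be continuous and nonincreasing in $t$. Assume that $D$ is $C^2$ with $-\Delta D\ge VD$ in $\{D<\infty\}$, and that $D<U$ at some point. If $g$ is locally Lipschitz and $D\ge U$ in $\R^N\backslash\Omega_g$, then \eqref{epi} has a monotone solution $u\le U$.
\end{prop}

\noindent{\bf Proof.}
The function $w_0=(U-D)_+\not\equiv0$ is continuous, nondecreasing in $t$, and zero outside $\Omega_g$. By convexity,
$$-\Delta w_0\le U^p-pU^{p-1}D\le w_0^p\quad\mbox{in }\{w_0>0\}.$$
Let $w_{j+1}\in C(\overline{\Omega_g})$ be the bounded solution of
$$-\Delta w_{j+1}+w_{j+1}=w_j^p+w_j\;\;\mbox{in }\Omega_g,\qquad w_{j+1}=0\;\;\mbox{on }\p\Omega_g.$$
The maximum principle for $-\Delta+1$ holds for bounded functions on any open set. It gives $0\le w_1\le U$ in $\Omega_g$ and $w_1\ge w_0$ in $\{w_0>0\}$. By induction, $w_j\le w_{j+1}\le U$. Comparing $w_{j+1}(y,t+\tau)$ with $w_{j+1}(y,t)$ for $\tau>0$, we see in the same way that each $w_j$ is nondecreasing in $t$.

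Since $U\le1$, all $w_j$ lie below the bounded solution of $-\Delta w+w=2$ vanishing on $\p\Omega_g$. Hence $u=\lim w_j$ attains the boundary value $0$ continuously. By elliptic regularity and the strong maximum principle, $u$ solves \eqref{epi}. Finally $u_t\ge0$, and $u_t\not\equiv0$ because of the boundary condition. \qed

\medskip
Suppose first that $p>p_c$ and $\kappa>\kappa_0$. Put $\gamma=m-\beta>0$ and $\theta=(m+\beta-\alpha)/\kappa$, so that $0<\theta<2\beta$. For $r>0$ define
$$H(r,t)=\int_0^\infty\frac{\tau^\theta\,d\tau}{\big(r^2+(t+\tau)^2\big)^{\beta+\frac12}}
=\int_t^\infty\frac{(\tau-t)^\theta\,d\tau}{(r^2+\tau^2)^{\beta+\frac12}}.$$
The first expression shows that $H_{rr}+\frac{2\beta+1}rH_r+H_{tt}=0$, since $(r^2+t^2)^{-\beta-1/2}$ solves this equation. The second shows that $H$ decreases in $t$, that $H\to0$ as $t\to\infty$, and that
$$H(r,t)\ge c_0|t|^\theta r^{-2\beta}\;\;\mbox{for }t<0,\qquad c_0:=\int_0^\infty(1+\tau^2)^{-\beta-\frac12}d\tau.$$
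Let $D=Lc_0^{-1}r^{-\gamma}H$, extended continuously by $+\infty$ on $\{r=0\}$. As $n-1-2\gamma=2\beta+1$ and $\gamma(n-2-\gamma)=m^2-\beta^2$, we get from \eqref{rad}
$$-\Delta D=\frac{m^2-\beta^2}{r^2}D\ge VD\quad\mbox{for }r>0.$$
For $t\le-r^\kappa$ we have $D\ge Lr^{\kappa\theta-\gamma-2\beta}=Lr^{-\alpha}>U$. Thus Proposition \ref{pBar} applies.

\medskip
To include $p=p_c$, we use a less explicit barrier. Let $\Phi=U_2-U_1>0$. By strict convexity, $\phi:=-\Delta\Phi-V\Phi$ is a smooth positive function of $y$. Denote by $G$ the Newtonian potential in $\R^N$, and set
$$\cG h=\sum_{j\ge0}(GV)^jGh\quad\mbox{for }h\ge0.$$
Since $\Phi$ is positive and superharmonic, $G(V\Phi+\phi)\le\Phi$. Iterating gives $\cG\phi\le\Phi$. Therefore $\nu(E)=\cG\big(\phi(y){\bf 1}_E(t)\big)(0)$ defines a finite measure on $\R$. We can then choose a smooth, positive, nonincreasing function $k$ with
$$\lim_{t\to-\infty}k(t)=\infty,\qquad\int_\R k\,d\nu<1.$$

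Let $D=\cG(\phi k)$, so that $D(0)<1=U(0)$. The potential $D=G(VD+\phi k)$ is finite at one point, so it is superharmonic and locally integrable. It solves $-\Delta D=VD+\phi k$ and is therefore smooth. As $\cG$ commutes with translations in $t$, $D$ is nonincreasing in $t$. Moreover $D\ge G(\phi k)\to\infty$ as $t\to-\infty$, locally uniformly in $y$. Hence there is a smooth $g$ with $D\ge1\ge U$ in $\{t\le g(y)\}$, and Proposition \ref{pBar} completes the proof of Theorem \ref{tEx}. \qed

\section{Nonexistence for all $p>1$}

We begin with a convexity property of monotone entire solutions. The device of testing with high powers of a negative part, against a weight of polynomial growth, comes from \cite{DSS}.

\begin{prop}\label{pCon}
Let $f\in C^1(\R)$ and let $u\in C^2(\R^N)$ be a monotone solution of $-\Delta u=f(u)$. Assume that $\int_{B_R}u_t^2\,dx\le CR^d$ for some $C,d>0$ and all $R\ge1$.
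\begin{itemize}
\item[(a)] If $f$ is convex on the range of $u$, then $u_{tt}\ge0$.
\item[(b)] If $f'$ is convex on the range of $u$, then $u_{tt}\equiv0$.
\end{itemize}
\end{prop}

\noindent{\bf Proof.}
Set
$$v=u_t,\quad\ell=\ln v,\quad\psi=\ell_t,\quad d\mu=v^2dx,\quad\cL=\Delta+2\nabla\ell\cdot\nabla=v^{-2}{\rm div}(v^2\nabla\,\cdot\,).$$
As $-\Delta v=f'(u)v$, we have $v\in W^{2,s}_{loc}$ for all $s<\infty$, and $\Delta\ell+|\nabla\ell|^2=-f'(u)$. Differentiating in the sense of distributions,
\begin{equation}\label{psi}
\cL\psi=-\p_t\big(f'(u)\big).
\end{equation}
In case (a), $f'(u)$ is nondecreasing in $t$, so $\cL\psi\le0$.

In case (b), $f'$ is locally Lipschitz on the range of $u$, which is an open interval. Hence $v\in W^{3,s}_{loc}$. Let $a=f''_+(u)$, where $f''_+$ is the right derivative of $f'$. Then \eqref{psi} reads $\cL\psi=-av$. Since $a$ is locally bounded and nondecreasing in $t$, $a_t$ is a nonnegative measure. We find
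$$\cL\psi_t=-2|\nabla\psi|^2-a_tv-av\psi,\qquad\cL\frac{\psi^2}2=|\nabla\psi|^2-av\psi.$$
The term $av\psi$ has no sign, but it cancels in the difference. Thus the Schwarzian derivative $S:=\psi_t-\frac12\psi^2$ satisfies
$$\cL S\le-3|\nabla\psi|^2.$$

Put $(h,F)=(\psi,0)$ in case (a) and $(h,F)=(S,3|\nabla\psi|^2)$ in case (b). In both cases $h\in W^{1,s}_{loc}$ is continuous, and
$$\int\nabla h\cdot\nabla\varphi\,d\mu\ge\int F\varphi\,d\mu$$
for every compactly supported $\varphi\ge0$ in $H^1$. Let $Z=\max(-h,0)$, $q\ge1$, $\eta\in C^1_c(\R^N)$, and
$$E=\int Z^{q+1}|\nabla\eta|^2d\mu,\qquad Q=\int Z^{q-1}|\nabla Z|^2\eta^2d\mu.$$
The choice $\varphi=Z^q\eta^2$ gives $\int FZ^q\eta^2d\mu+qQ\le2\sqrt{QE}$. Hence
\begin{equation}\label{cac}
\sqrt Q\le\frac2q\sqrt E,\qquad\int FZ^q\eta^2d\mu\le4E.
\end{equation}

\smallskip
In case (a), let $A=\int Z^{q+3}\eta^2d\mu$. We expand the identity $\int\p_t(v^2Z^{q+2}\eta^2)\,dx=0$ and use $\psi=-Z$ on $\{Z>0\}$. This yields
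\begin{align*}
2A&=(q+2)\int Z^{q+1}Z_t\eta^2d\mu+2\int Z^{q+2}\eta\eta_t\,d\mu\\
&\le\sqrt A\,\big((q+2)\sqrt Q+2\sqrt E\big)\le8\sqrt{AE}.
\end{align*}
So $A\le16E$.

\smallskip
In case (b), let
$$A=\int Z^{q+2}\eta^2d\mu,\quad X=\int\psi^2Z^{q+1}\eta^2d\mu,\quad P=\int\psi_t^2Z^q\eta^2d\mu.$$
By \eqref{cac}, $P\le\frac43E$. The identity $\int\p_t(v^2\psi Z^{q+1}\eta^2)\,dx=0$ gives
$$\int(\psi_t+2\psi^2)Z^{q+1}\eta^2d\mu\le\sqrt X\,\big((q+1)\sqrt Q+2\sqrt E\big)\le6\sqrt{XE}\le X+9E.$$
On $\{Z>0\}$ we have $\psi_t+2\psi^2=\psi^2+2Z+3\psi_t$. So the left-hand side is at least
$$X+2A-3\sqrt{PA}\ge X+A-\tfrac94P\ge X+A-3E,$$
and $A\le12E$.

\smallskip
Let $Y=Z^2$ in case (a) and $Y=Z$ in case (b). We have proved that, for every $k\ge3$,
$$\int Y^k\eta^2d\mu\le16\int Y^{k-1}|\nabla\eta|^2d\mu.$$
Take $\eta=\zeta^k$, where $0\le\zeta\in C^1_c(B_{2R})$, $\zeta=1$ in $B_R$ and $|\nabla\zeta|\le2/R$. By H\"older's inequality,
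$$\int_{B_R}Y^kd\mu\le(16k^2)^k\int|\nabla\zeta|^{2k}d\mu\le C_kR^{d-2k}.$$
Fixing $k>d/2$ and letting $R\to\infty$, we get $Y\equiv0$, that is, $h\ge0$. This proves (a). In case (b),
$$\p_t^2\big(v^{-1/2}\big)=-\tfrac12v^{-1/2}S\le0.$$
A positive concave function on $\R$ is constant, so $v_t\equiv0$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{tEnt}.}
Let $u$ be a monotone solution of \eqref{ent}. By \eqref{far} with $q=R=1$,
\begin{equation}\label{unit}
\sup_{x_0\in\R^N}\int_{B_1(x_0)}\big(|\nabla u|^2+|u|^{p+1}\big)dx<\infty.
\end{equation}
So the growth assumption of Proposition \ref{pCon} holds with $d=N$. Part (a) applies if $u>0$, and part (b) applies if $p\ge2$. Either way $u_{tt}\ge0$. Then $u(y,t)\ge u(y,0)+tu_t(y,0)\to\infty$ as $t\to\infty$, uniformly for $|y|\le1$. This contradicts \eqref{unit}. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{tLip}.}
Suppose that $u$ is a monotone solution of \eqref{epi}. Set
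$$\ub(y)=\lim_{t\to\infty}u(y,t)>0,\qquad W=\ub^{\,p-1}.$$
We apply \eqref{far} with $q=R=1$ and $x_0=(y_0,T)$, and let $T\to\infty$. It follows that $\ub$ is finite a.e.\ and
\begin{equation}\label{ubar}
\sup_{y_0\in\R^n}\int_{|y-y_0|<1}\big(|\nabla\ub|^2+\ub^{\,p+1}\big)dy<\infty.
\end{equation}
By monotone convergence, $-\Delta\ub=W\ub$ weakly in $\R^n$. Next we test the stability of $u$ with $\varphi(y)\zeta\big((t-T)/\Lambda\big)$, and let $T\to\infty$ and then $\Lambda\to\infty$. By density and Fatou's lemma, we obtain
\begin{equation}\label{form}
\int W\varphi^2dy\le\int|\nabla\varphi|^2dy\quad\mbox{for all }\varphi\in H^1(\R^n).
\end{equation}

Extend $u$ by zero to $\R^N$. For $\e>0$, the function $(u-\e)_+$ is locally Lipschitz and satisfies $-\Delta(u-\e)_+\le u^p$ weakly in $\R^N$. Therefore
$$\int|\nabla(u-\e)_+|^2\eta^2dx\le2\int u^{p+1}\eta^2dx+4\int u^2|\nabla\eta|^2dx,\quad\eta\in C^1_c(\R^N).$$
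Letting $\e\to0$ and using $u\le\ub$ with \eqref{ubar}, we get
\begin{equation}\label{sub}
\sup_{x_0\in\R^N}\int_{B_1(x_0)}|\nabla u|^2dx<\infty,\qquad-\Delta u\le Wu\;\;\mbox{weakly in }\R^N.
\end{equation}

\smallskip
Let $\Gamma(t,s)=(4\pi s)^{-1/2}e^{-t^2/4s}$, and put
$$M=\sqrt{8n},\qquad c=\int_{-\infty}^{-1-KM}\Gamma(t,1)\,dt\in(0,1).$$
Fix $t_0\in\R$. For $s>0$ define
$$z(y,s)=\int_\R u(y,t)\Gamma(t-t_0,s)\,dt,\qquad\omega=\big(z-(1-c)\ub\big)_+.$$
Then $0\le z\le\ub$ and $|z_s|\le C\ub/s$. For fixed $s$, the $L^2$ norms of $\nabla z$ on unit balls are bounded, by \eqref{sub}.

Let $s\ge s_0:=(|t_0|+K)^2$ and $|y|\le M\sqrt s$. If $t-t_0\le-(1+KM)\sqrt s$, then $t\le-K(1+|y|)\le g(y)$, so $u(y,t)=0$. These values of $t$ carry mass $c$ for the Gaussian. Hence $z\le(1-c)\ub$, that is,
\begin{equation}\label{van}
\omega(y,s)=0\quad\mbox{for }s\ge s_0,\;\;|y|\le M\sqrt s.
\end{equation}

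We test \eqref{sub} with $\varphi(y)\Gamma(t-t_0,s)$, use $\Gamma_{tt}=\Gamma_s$, and subtract $1-c$ times the equation of $\ub$. For $0\le\varphi\in C_c^\infty(\R^n)$, this gives
$$\int z_s\varphi\,dy\ge\int\nabla\big(z-(1-c)\ub\big)\cdot\nabla\varphi\,dy-\int W\big(z-(1-c)\ub\big)\varphi\,dy.$$
Let $\xi=-|y|^2/4s$. In view of the uniform local bounds, we may take $\varphi=\omega e^\xi$, after cutting off and approximating in $H^1\cap L^{p+1}$. By \eqref{form},
\begin{align*}
\int z_s\omega e^\xi dy&\ge\int\Big(|\nabla(\omega e^{\xi/2})|^2-W\omega^2e^\xi-\frac14|\nabla\xi|^2\omega^2e^\xi\Big)dy\\
&\ge-\frac14\int|\nabla\xi|^2\omega^2e^\xi dy.
\end{align*}
Consequently $I(s):=\int\omega^2e^\xi dy$ satisfies
$$I'(s)\ge\int\Big(\xi_s-\frac12|\nabla\xi|^2\Big)\omega^2e^\xi dy=\int\frac{|y|^2}{8s^2}\,\omega^2e^\xi dy.$$
Thus $I$ is nondecreasing on $(0,\infty)$. By \eqref{van} we also have $I'\ge nI/s$ for $s\ge s_0$, so $s^{-n}I(s)$ is nondecreasing there. On the other hand, \eqref{ubar} gives $I(s)\le Cs^{n/2}$ for $s\ge1$. Hence $I=0$ on $[s_0,\infty)$, and then on $(0,\infty)$.

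\smallskip
So $z(\cdot,s)\le(1-c)\ub$ a.e.\ for every $s>0$. Letting $s\to0$, we find $u(\cdot,t_0)\le(1-c)\ub$ a.e. The constant $c$ does not depend on $t_0$. Letting $t_0\to\infty$, we arrive at $\ub\le(1-c)\ub$, which is impossible since $0<\ub<\infty$ a.e. \qed

\section{Further results}

We now consider
\begin{equation}\label{gen}
-\Delta u=f(u)\;\;\mbox{in }\R^N,\qquad f\in C^1(\R),\;\;f\ge0.
\end{equation}
Theorem \ref{tEnt} can be destroyed by changing $s^p$ on an arbitrarily short interval.

\begin{thm}\label{tGap}
Let $N\ge12$ and $p\ge p_c$. For every small $\delta>0$ there is a smooth $\chi:\R\to(0,1]$, equal to $1$ outside $(1,1+3\delta)$, such that \eqref{gen} with $f(s)=\chi(s)s_+^p$ has a monotone solution satisfying $0<u\le U_2(y)$.
\end{thm}

The idea is to open a gap in the family of stable radial solutions in $\R^n$, and to cross it with a solution in one more variable. Related constructions appear in the work of Bangert \cite{Ba} and Jerison--Monneau \cite{JM}.

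\medskip
\noindent{\sl Proof.}
Let $\e=\frac1{48n}$. Choose $\chi$ as in the statement, with $\e\le\chi\le1$ and $\chi=\e$ on $[1+\delta,1+2\delta]$. Let $u_b(r)$ be the radial solution of $-\Delta u=f(u)$ in $\R^n$ with $u_b(0)=b$. It is globally defined, nonincreasing in $r$, and $C^1$ in $b$. Put
$$b_1=1+2\delta,\qquad b_2=1+(6n+3)\delta,\qquad r_0^2=2n(b_2-1)/\e.$$
We take $\delta$ so small that $b_2^p\le2$, $b_2<\frac32$, and
\begin{equation}\label{small}
U_2>\frac32,\qquad r|U_2'|<\frac m2\qquad\mbox{on }[0,r_0].
\end{equation}

We first claim that {\sl $u_a$ is unstable in $\R^n$ for some $a\in(b_1,b_2)$.} As long as $u_{b_1}\ge1+\delta$, we have $-\Delta u_{b_1}\le2\e$, hence $u_{b_1}\ge b_1-\e r^2/n$. Therefore
$$u_{b_1}(r)\ge1+\delta\quad\mbox{for }r^2\le48n^2\delta.$$
Let $\rho$ be the radius where $u_{b_2}=1+3\delta$. Since $1\le f(u_{b_2})\le2$ on $[0,\rho]$, we have $6n^2\delta\le\rho^2\le12n^2\delta$, and $-r^{n-1}u_{b_2}'\ge\rho^n/n$ for $r\ge\rho$. Integrating over $[\rho,2\rho]$,
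$$u_{b_2}(2\rho)\le1+3\delta-\frac{\rho^2}{2n^2}\le1<u_{b_1}(2\rho).$$
So there is $a\in(b_1,b_2)$ for which $J=\p_bu_b|_{b=a}$ is negative at $r=2\rho$. Now $J$ solves the linearized equation and $J(0)=1$, so it has a first zero $r_1<2\rho$. The first Dirichlet eigenvalue of $-\Delta-f'(u_a)$ is then zero in $\{r<r_1\}$ and negative in $\{r<2\rho\}$. This proves the claim.

\medskip
Next we show that
\begin{equation}\label{below}
u_b<U_2\;\;\mbox{in }\R^n\quad\mbox{for all }0\le b\le b_2.
\end{equation}
For $b\le1$ this follows from \eqref{rad}. If $1<b\le b_2$, then $u_b$ reaches the value $1$ at some $r_b\le r_0$, because $f\ge\e$ on $[1,b_2]$. Let $z=U_2-u_b$ and $Y=r^mz$. By \eqref{small}, $z>0$ on $[0,r_b]$ and $Y'(r_b)>0$. For $r>r_b$ we have $f(u_b)=(u_b)_+^p$. So, as long as $z>0$,
$$-\Delta z\le pU_2^{p-1}z\le\frac{m^2}{r^2}z,\qquad(rY')'=r^{m+1}\Big(\Delta z+\frac{m^2}{r^2}z\Big)\ge0.$$
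Hence $Y$ keeps increasing, and \eqref{below} follows.

\medskip
Fix a smooth nondecreasing $\sigma$ with $\sigma=0$ on $(-\infty,0]$ and $\sigma=1$ on $[1,\infty)$. For $R>0$, consider the problem
$$-\Delta w=f(w)\;\;\mbox{in }\{|y|<R\}\times\R,\qquad w=U_2(R)\sigma(t)\;\;\mbox{for }|y|=R.$$
Here $0$ is a subsolution and $U_2$ is a supersolution. Choose $\lambda>0$ such that $f(s)+\lambda s$ is increasing on $[0,2]$, and run the monotone iteration for $-\Delta+\lambda$ starting from $0$. As in Proposition \ref{pBar}, we obtain a solution $w_R$ that is radial in $y$ and nondecreasing in $t$, with $0\le w_R\le U_2$.

Its limits $w^\pm$ as $t\to\pm\infty$ are radial solutions in $\{|y|<R\}$, with $w^-(R)=0$ and $w^+(R)=U_2(R)$. By \eqref{rad} and Hardy's inequality,
$$\int|\nabla w^-|^2\le\int U_2^{p-1}(w^-)^2\le\frac1p\int|\nabla w^-|^2,$$
so $w^-\equiv0$. On the other hand, $w^+=u_b$ with $b=w^+(0)$, and \eqref{below} forces $b>b_2>a$. Hence $w_R$ is monotone, thus stable, and $w_R(0,t_R)=a$ for some $t_R$.

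Along a sequence $R\to\infty$, the functions $w_R(y,t+t_R)$ converge in $C^2_{loc}(\R^N)$ to a stable solution $u$ of \eqref{gen}. It is radial in $y$ and satisfies
$$0\le u\le U_2,\qquad u_t\ge0,\qquad u(0)=a.$$
If $u_t\equiv0$, then $u=u_a(|y|)$. Testing with $\varphi(y)\zeta(t/\Lambda)$ and letting $\Lambda\to\infty$, we would find that $u_a$ is stable in $\R^n$, contrary to the claim. Therefore $u_t>0$, and so $u>0$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{tAll}.}
The existence statements are contained in Theorems \ref{tEx} and \ref{tGap}. We include the short arguments for the converse.
\begin{itemize}
\item Let $p<p_c$, and let $u$ be a monotone solution of \eqref{epi} with vertical limit $\ub$. Apply \eqref{far} with $x_0=(0,T)$ and let $T\to\infty$. This gives
$$\int_{|y|<R/2}\ub^{\,p+q}dy\le CR^{n-2\frac{p+q}{p-1}}.$$
For a suitable $q$ the exponent is negative. So $\ub\equiv0$, a contradiction.

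\item Let $N\le11$, and let $u$ be a bounded monotone solution of \eqref{gen}. Its limits as $t\to\pm\infty$ are bounded stable solutions in $\R^n$. By \cite[Theorem 1]{DF}, such solutions are constant when $f\ge0$ and $n\le10$. Call them $c_-<c_+$. Following Ambrosio--Cabr\'e \cite{AC}, let $F'=f$ and $u^\tau=u(y,t+\tau)$. Then
$$\frac d{d\tau}\int_{B_R}\Big(\frac12|\nabla u^\tau|^2-F(u^\tau)\Big)dx=\int_{\p B_R}\p_\nu u^\tau\,u^\tau_t.$$
Integrating over $\tau\in\R$, we get
$$|B_R|\big(F(c_+)-F(c_-)\big)\le\|\nabla u\|_\infty(c_+-c_-)|\p B_R|.$$
Letting $R\to\infty$ shows that $f=0$ on $[c_-,c_+]$. So $u$ is bounded and harmonic, hence constant, a contradiction. \hfill\qed
\end{itemize}

\begin{rem}
Bounded solutions have bounded gradient. So by Proposition \ref{pCon}, if $f$ or $f'$ is convex, then $-\Delta u=f(u)$ has no bounded monotone entire solution in any dimension. No sign condition on $f$ is needed for this.
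\end{rem}

\begin{rem}
Theorem \ref{tEnt} does not cover sign-changing solutions for $1<p<2$, where $|s|^{p-1}$ is not convex. For $N\le15$ such monotone solutions are excluded by \cite[Theorem 1]{Fa}, since the Joseph--Lundgren exponent of dimension $N$ is then larger than $2$. We do not know whether they can exist in high dimensions.
\end{rem}

\end{document}
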